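\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\LARGE\bf Strange Attractors with Turns of Any Order,\\[2mm] in Any Dimension}

\bigskip
{\bf TABLE OF CONTENTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent 1 Statements of Results\\
2 Preliminaries

\smallskip\noindent PART I \ Selecting Parameters\\
3 The Critical Set\\
4 Iteration of Curves\\
5 Measure of Selected Parameters

\smallskip\noindent PART II \ Properties of the Selected Maps\\
6 Hyperbolic Behavior\\
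7 SRB Measures

\smallskip\noindent APPENDIX\\
A Examples and Counterexamples\\
B Computational Proofs

\bigskip

Jakobson \cite{J} proved that chaotic quadratic maps occupy a set of parameters of positive measure. Benedicks and Carleson \cite{BC} carried this over to the H\'enon family. Wang and Young \cite{WY1} turned it into a general theorem on strongly dissipative maps whose singular limit is a map of a circle or an interval. They assume that the critical points of the limit map are quadratic and non-recurrent, that the perturbed maps are embeddings of a surface, and that a non-degeneracy condition holds at the turns.

We show that the selection of parameters needs none of these assumptions. We also show that two of the remaining ones, the smoothness of the perturbation and the strength of the contraction, cannot be dropped.

\bigskip\noindent{\large\bf Setting of this paper}\medskip

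Let $f_a$ be a family of circle or interval maps, passing transversally through a Collet--Eckmann map with subexponential recurrence whose critical points have order at most $\ell$. We study {\it all} $C^\ell$-small perturbations of
$$(x,y)\mapsto (f_a(x),0),$$
where $y$ ranges over the unit ball of an arbitrary Banach space. The maps need not be injective, and nothing is assumed about Jacobians. Inflection points are allowed, and critical points may split or disappear as $a$ varies.

\bigskip\noindent{\large\bf Overview of Results}

\head{Selection of parameters and the critical set.} Outside a set of parameters whose relative measure is polynomially small, derivatives grow exponentially along all critical orbits, and these orbits approach the critical set slowly. The constants do not depend on the dimension.

\head{Hyperbolic behavior and SRB measures.} For the selected maps, the largest Lyapunov exponents of all invariant measures are bounded below by a positive constant. Finitely many SRB measures describe all but a small fraction of the initial conditions.

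\head{Sharpness.} The results are false for $C^{\ell-1}$-small perturbations. They are also false, in every finite smoothness, if the second coordinate is only required to be a contraction.

\medskip
The closest earlier results are the following. Wang and Young extended their theory to all finite dimensions in \cite{WY2}, \cite{WY3}; see also \cite{V}. They keep the Misiurewicz condition, quadratic turns, injectivity, three derivatives, and conditions on the turns and on the Jacobian. Takahasi \cite{Ta} and Berger \cite{Be} treat non-invertible planar maps near the quadratic Chebyshev map, the latter in the $C^2$ topology. The infinite-dimensional examples of \cite{LWY} rest on a reduction to finitely many dimensions. Critical points of higher order and recurrent critical orbits are covered in dimension one by \cite{TTY}, \cite{Ts} and \cite{GS}. We know of no earlier selection theorem of this kind for degenerate turns in dimension two or more, or for general perturbations in infinite dimensions.

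Degenerate critical points cannot be continued in the parameter, and we do not try to follow them. Instead we cover the nearly critical values, at each scale separately, by a small number of clusters. Bound periods and the exclusion of parameters come from \cite{BC}, as does the principle that strong dissipation keeps the critical set small. We also use the smallness of near-critical values in the spirit of \cite{Yo}, a comparison of phase and parameter over short times as in \cite{AM}, a growth estimate modeled on \cite{CZ}, and hyperbolic times as in \cite{ABV}. Our definition of the critical set is close to those of \cite{PR} and \cite{CP}.

We do not extend the planar description of critical regions, the coding or the mixing results of \cite{WY1}, and we do not prove that the basins have full measure. The proofs of Theorems \ref{t1}--\ref{t3} are self-contained. Results on one-dimensional maps are quoted only in Appendix A.

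\section{Statements of Results}

\subsection{Setting}

\head{Step I.} Let $N$ be a circle or a compact interval, let $\ell\ge2$, and let $f_a:N\to N$ be a family that is $C^\ell$ in $(x,a)$. We assume that $f=f_{a^*}$ maps $N$ into its interior and satisfies:
\begin{itemize}
\item[(H1)] $f$ has a critical point. Every critical point $\hat x$ is interior, and $f^{(m)}(\hat x)\ne0$ for some $m\le\ell$.
\item[(H2)] For every critical point $\hat x$,
$$\liminf_{n\to\infty}\tfrac1n\log|(f^n)'(f\hat x)|>0,\qquad \lim_{n\to\infty}\tfrac1n\log|f'(f^n\hat x)|=0 .$$
\item[(H3)] If the orbit of $x$ contains no critical point, then $|(f^n)'(x)|>1$ for some $n$.
\item[(H4)] For every critical point $\hat x$, \ $\displaystyle\sum_{j\ge0}\frac{\partial_af_{a^*}(f^j\hat x)}{(f^j)'(f\hat x)}\ne0$.
\end{itemize}
For $C^\infty$ interval maps satisfying (H1) and (H2), condition (H3) says only that all cycles are repelling (Sect.~\ref{A2}). Condition (H4) is the transversality condition of \cite{Ts}.

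\head{Step II.} Let $B$ be the closed unit ball of a Banach space $Y$, and let $M=N\times B$ with the maximum norm. We consider
\begin{equation}\label{map}
T_a(x,y)=\big(f_a(x)+u(x,y,a),\ v(x,y,a)\big),
\end{equation}
where $u$ and $v$ are $C^\ell$, and $\|\cdot\|_\ell$ denotes the $C^\ell$ norm in all variables. After a rescaling of $y$, the families of \cite{WY1} are of this form with $\ell=2$ (Sect.~\ref{A1}). So are recursions with infinite memory such as $x_{n+1}=f_a(x_n)+\varepsilon g(bx_{n-1},b^2x_{n-2},\dots)$.

\head{Notation.} We write $z=(x,y)$, $e=(1,0)$, $T=T_a$ and $J_h=[a^*-h,a^*+h]$. The letter $K$ stands for large constants depending only on $\{f_a\}$ and $\ell$. Its value may change from line to line. A {\it tangent orbit} is a sequence $(z_j,w_j)$ with $z_{j+1}=Tz_j$ and $w_{j+1}=DT(z_j)w_j$. It is {\it full} if it is indexed by $\mathbb Z$.

\subsection{Critical set and hyperbolic behavior}

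Given $\delta>0$, the {\bf critical set} $\cC$ consists of the pairs $(z_0,w_0)$ with $\|w_0\|=1$ that lie on a full tangent orbit with $\|w_j\|\le\delta^j$ for all $j\in\mathbb Z$. It is a set of tangent vectors because a point may have several pasts.

\begin{theorem}[\bf Parameter selection and the critical set]\label{t1}
Assume {\rm(H1)--(H4)}. There are $c,K>0$, and for every small $\alpha>0$ there are $\delta,b,\kappa,C,h_0>0$, all independent of $Y$, with the following property. If
$$h<h_0,\qquad \|u\|_\ell\le h^K,\qquad \|v\|_\ell\le b,$$
then there is a compact set $\Delta\subset J_h$ with $|J_h\setminus\Delta|\le h^{1+\kappa}$ such that the following hold for $a\in\Delta$, $(z,w)\in\cC$ and $j\ge0$. With $z_j=T^{j+1}z$ and $w_j=DT^j(z_0)e$,
\begin{itemize}
\item[(i)] $\|w_j\|\ge K^{-1}e^{cj}$ and $\|DT^j(z)w\|\le(Kb)^j$;
\item[(ii)] the distance from $(z_j,w_j/\|w_j\|)$ to $\cC$ is at least $C^{-1}e^{-K\alpha j}$.
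\end{itemize}
\end{theorem}

The bound $b$ does not depend on $h$. {\bf Theorems \ref{t2} and \ref{t3} concern $T=T_a$ with $a\in\Delta$.}

\begin{theorem}[\bf Hyperbolic behavior]\label{t2}
\begin{itemize}
\item[(1)] The largest Lyapunov exponent of every ergodic invariant probability measure is at least $c/(40\ell)$. In particular $T$ has no attracting periodic orbit.
\item[(2)] Every bounded full tangent orbit that is not identically zero contains a nonzero multiple of a vector of $\cC$.
\end{itemize}
\end{theorem}

\subsection{SRB measures}

An {\it unstable curve} is a $C^1$ curve $\gamma_0:x\mapsto(x,\varphi(x))$ for which there are curves $\gamma_{-j}$, with $T\gamma_{-j-1}=\gamma_{-j}$, whose Lipschitz constants tend to zero exponentially. An ergodic invariant probability measure with a positive exponent is an {\bf SRB measure} if it dominates a nonzero integral of length measures on unstable curves. For diffeomorphisms this is, by ergodicity, the usual notion.

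\begin{theorem}[\bf SRB measures and their basins]\label{t3}
There are finitely many SRB measures with the following property. For every $y\in B$, the point $(x,y)$ is generic for one of them for all $x\in N$ outside a set of measure $h^\kappa$.
\end{theorem}

\begin{coro}[\bf Global form]\label{c1}
Let $S$ be the set of parameters in a compact interval at which Step I holds. As $\|u\|_\ell+\|v\|_\ell\to0$, the outer measure of the set of $a\in S$ for which $T_a$ has no SRB measure, or has an attracting periodic orbit, tends to zero.
\end{coro}

For $f_a(x)=1-ax^d$ with $d$ even, $S$ contains almost every Collet--Eckmann parameter. The corollary therefore applies to the H\'enon maps $(x,y)\mapsto(1-ax^d+y,\,bx)$ of degree $d=4,6,\dots$ as $b\to0$.

\subsection{Sharpness}

\begin{theorem}[\bf Smoothness and strong contraction are needed]\label{t4}
\begin{itemize}
\item[(1)] Let $f_a(x)=1-ax^\ell$ with $\ell$ even, and let $Y=\{0\}$. There are $u$ with $\|u\|_{\ell-1}$ arbitrarily small for which no $T_a$ has an SRB measure.
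\item[(2)] Let $f_a(x)=1-ax^2$, and let $Y$ be the Hilbert space of square-summable sequences. There is a set $S$ of positive measure, consisting of parameters at which Step I holds, with the following property. For every $r$ there is an affine map $v$ with $\|\partial_yv\|<1$, and there are $u$ with $\|u\|_r$ arbitrarily small, such that $T_a$ has an attracting periodic orbit for every $a\in S$.
\end{itemize}
\end{theorem}

We do not know whether the contraction must be strong when $Y$ has a given finite dimension.

\section{Preliminaries}

Throughout, $a\in J_h$, $\|u\|_\ell,\|v\|_\ell\le b$, and $b,h$ are small. The $C^\ell$ norm of $(z,a)\mapsto T_a^jz$ is at most $K^j$.

\subsection{Linear algebra}

For vectors $\xi,w$, let $\xi\wedge w$ be the bilinear form $(\pi,\pi')\mapsto\pi(\xi)\pi'(w)-\pi(w)\pi'(\xi)$ on the dual space, with its operator norm. The derivative $DT$ is the sum of an operator of rank at most one and a term of $C^{\ell-1}$ norm $O(b)$. So the operator that $DT(z)$ induces on antisymmetric forms has $C^{\ell-1}$ norm at most $Kb$ as a function of $z$. In particular
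\begin{equation}\label{wedge}
\|DT\xi\wedge DTw\|\le Kb\,\|\xi\wedge w\|.
\end{equation}

Let $(z_j,w_j)$ be a tangent orbit of nonzero vectors, and choose unit functionals $\pi_j$ with $\pi_j(w_j)=\|w_j\|$. Suppose $\xi_{j+1}=DT(z_j)\xi_j+R_j$. The {\it coefficients} $\sigma_j=\pi_j(\xi_j)/\|w_j\|$ of $\xi_j$ satisfy
\begin{equation}\label{coef}
\|\xi_j-\sigma_jw_j\|\le\frac{\|\xi_j\wedge w_j\|}{\|w_j\|},\qquad
|\sigma_{j+1}-\sigma_j|\le\frac{K\|\xi_j-\sigma_jw_j\|+\|R_j\|}{\|w_{j+1}\|}.
\end{equation}
For the second inequality, apply $\pi_{j+1}$ to $\xi_{j+1}-\sigma_jw_{j+1}$.

For a tangent orbit $(z_j,w_j)_{0\le j\le n}$ with $\|w_0\|=1$ we write
$$L_j=\log\|w_j\|,\qquad D_j=\max_{j\le i\le n}(L_j-L_i).$$
Below, $(z_j',w_j')$ is a second tangent orbit, for a parameter $a'$.

\begin{lemma}\label{lin}
{\rm(a)} $\|DT^{j-i}(z_i)\|\le Ke^{L_j-L_i+2D_i}$ for $i\le j\le n$.

{\rm(b)} Let $E=e^{2D_0}\|w_0'-w_0\|+\sum_{j<n}e^{D_j+2D_{j+1}}(\|z_j'-z_j\|+|a'-a|)$. If $KE\le1$, then $\|w_j'-w_j\|\le KE\|w_j\|$ for $j\le n$.
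\end{lemma}

\begin{proof}
(a) Let $\xi_j=DT^{j-i}(z_i)\xi$ with $\|\xi\|=1$. Then $|\sigma_i|\le e^{-L_i}$, and (\ref{wedge}) and (\ref{coef}) give
\begin{equation}\label{split}
\|\xi_j-\sigma_jw_j\|\le2(Kb)^{j-i}e^{D_i},\qquad|\sigma_{j+1}-\sigma_j|\le K(Kb)^{j-i}e^{2D_i-L_i}.
\end{equation}
Sum the second estimate, and use $L_j-L_i+D_i\ge0$ for the first.

(b) We have
$$w_j'-w_j=DT^j(z_0)(w_0'-w_0)+\sum_{i<j}DT^{j-i-1}(z_{i+1})\big(DT_{a'}(z_i')-DT_a(z_i)\big)w_i'.$$
Apply (a), assuming inductively that $\|w_i'\|\le2e^{L_i}\le 2e^{L_{i+1}+D_i}$.
\end{proof}

\begin{corollary}\label{shadow}
Suppose $D_j\le H$ for all $j\le n$, where $e^H\ge Kn$. If
$$d:=e^{10H}\Big(e^{L_n}\big(\|z_0'-z_0\|+|a'-a|\big)+\|w_0'-w_0\|\Big)\le\tfrac14,$$
then $\|z_j'-z_j\|\le d$ and $\|w_j'-w_j\|\le d\|w_j\|$ for $j\le n$.
\end{corollary}

\begin{proof}
Join $(z_0,w_0,a)$ to $(z_0',w_0',a')$ by a segment. Suppose that the estimate on vectors holds along the segment up to time $j$. Lemma \ref{lin}(a) then bounds $\|DT^{j-i}\|$ along these orbits by $Ke^{L_n+4H}$. Hence $\|z_j'-z_j\|\le e^{L_n+5H}(\|z_0'-z_0\|+|a'-a|)$. Lemma \ref{lin}(b) now gives the estimate on vectors at time $j+1$.
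\end{proof}

\subsection{Curves and turns}

A vector $w$ is {\it horizontal} if $|dx(w)|=\|w\|$. A {\bf graph} is a curve $\gamma:x\mapsto(x,\varphi(x))\in M$ over an interval, with $\|\varphi^{(i)}\|\le1$ for $1\le i\le\ell$. Lengths and measures on a graph are those of its base. Proofs omitted in the rest of this section are in Appendix B.

\begin{lemma}\label{graph}
Given $\Lambda$, the following holds for small $b$. Let $\gamma$ be a graph or a line segment, and let $n\ge1$. If $\|(T^j\gamma)'\|\le\Lambda^{n-j}\|(T^n\gamma)'\|$ everywhere, for all $j<n$, then $T^n\gamma$ is a graph.
\end{lemma}

\begin{lemma}[\bf Shape of a turn]\label{turn}
Let $\gamma$ be a graph, $k\ge1$, and $w_j(x)=DT^j(T\gamma(x))e$. Suppose that $x_0$ is near a critical point of $f$ and that $\|w_j(x_0)\|\ge K^{-1}$ for $j\le k$. Then there is a function $g$ on $\{|x-x_0|\le K^{-k}\}$ with
$$\|(T^{k+1}\gamma)'(x)-g(x)w_k(x)\|\le(Kb)^k .$$
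It takes each value fewer than $\ell$ times, and for every $\lambda>0$ the components of $\{|g|\le\lambda\}$ have length at most $K\lambda^{1/\ell}$.
\end{lemma}

\begin{lemma}\label{cover}
If $2\le\Lambda\le1/b$, then $T^kM$ is covered by $(K\Lambda)^k$ sets of diameter $K\Lambda^{-k}$. In particular $\Omega=\bigcap_k\overline{T^kM}$ is compact and attracts $M$.
\end{lemma}

\begin{proof}
The image of a set of diameter $\rho$ has $x$-diameter at most $K\rho$ and $y$-diameter at most $b\rho$. It can therefore be cut into $K\Lambda$ sets of diameter $\rho/\Lambda$.
\end{proof}

\subsection{One-dimensional dynamics}

The next inequality is of a type introduced by Nowicki \cite{No}.

\begin{lemma}\label{oned}
There is $c>0$ such that $|(f^n)'(x)|\ge K^{-1}e^{4cn}\min_{i<n}|f'(f^ix)|$ for all $x$ and $n\ge1$.
\end{lemma}

Given $r\ge K$ and a tangent orbit, a {\it drop} is a difference $L_j-L_{j+1}$ that exceeds $r$. Let $Q_n$ be the sum of the drops with $j<n$.

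\begin{lemma}\label{drops}
If $b$ and $h$ are small depending on $r$, then for all $i\le j$
$$L_j-L_i\ge3c(j-i)-5(Q_j-Q_i)-3r .$$
\end{lemma}

\bigskip\centerline{\bf PART I \ \ SELECTING PARAMETERS}

\section{The Critical Set}

\subsection{Constants and bound periods}

Let $c$ be as in Lemma \ref{oned}, and let $\eta=c/(20\ell)$. The constants
$$\beta,\quad\alpha,\quad\delta,\quad\theta,\quad b,\quad h$$
are chosen in this order, each small in terms of the earlier ones. The numbers $p_0,q,l_0,p_1,r$ introduced below are fixed right after $\delta$. The letter $C$ denotes constants that may depend on $\alpha$ and $\delta$, but not on $\theta$, $b$ or $h$.

Put $k(n)=\lceil\theta n\rceil$. Since $b$ is chosen after $\theta$, a quantity of size $K^nC^{k(n)}b^{k(n)/3}$ is smaller than any given $K^{-n}$. We call such a quantity {\it negligible}.

A segment of tangent orbit ending at time $n$ is {\bf regular} if $\|w_j\|\le\delta^{j-n}\|w_n\|$ along it. A horizontal vector has {\bf age $k$} if it is the end of a regular segment of length $k$ that starts in $T^kM$. A graph has age $k$ if all its tangent vectors do. Age $k$ implies all smaller ages. A concatenation of regular segments is regular. So the end of a regular segment of length $t$ has age $\lfloor t/2\rfloor$, and it also has any age that its beginning has.

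\begin{definition}
A {\bf return} is a pair $(z,w)$ with $w$ a horizontal unit vector and $|f'(x)|\le8\delta$. Its {\bf bound period} is
$$p(z,w)=\min\{j\ge1:\|DT^j(z)w\|\ge e^{\eta j}\}\le\infty .$$
Its {\bf critical orbit} is $z_j=T^{j+1}z$, $w_j=DT^j(z_0)e$, $j\ge0$.
\end{definition}

Since $\|DT(z)w\|\le9\delta$, all bound periods exceed $p_0:=\lfloor|\log\delta|/K\rfloor$.

\subsection{Getting started}

For a critical orbit, let $n_*$ be the first $j$ with $L_j+\alpha^2j>|\log h|$. We always have $n_*\ge n_0:=\lfloor|\log h|/K\rfloor$. Until time $n_*$, the orbit copies a critical orbit of $f$. This is the content of the next lemma, which is proved in Appendix B and is the only place where $\|u\|_\ell\le h^K$ is used.

\begin{lemma}\label{start}
There is an increasing function $\omega(j)=o(j)$, depending only on $\{f_a\}$, with the following property. If $p(z,w)>n$, then for $i\le j\le\min(n,n_*)$ the critical orbit satisfies
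$$L_j\ge4cj-K,\qquad L_j-L_i\ge4c(j-i)-\omega(j).$$
\end{lemma}

We may assume that $e^{\omega(j)}\ge Kj$, and that $\omega(j)\le\alpha^3j$ for $j\ge p_0-1$.

\subsection{The rule of exclusion}

Let $\cX_n(a)$ be the set of returns with $p(z,w)>n$ which, if $n>n_0$, also have age $k(n)$. These sets decrease with $n$. Write $n'=n-\lceil\alpha n\rceil$. Put $\Delta_n=J_h$ for $n\le n_0$. For $n>n_0$, let $\Delta_n$ be the set of $a\in\Delta_{n-1}$ such that
\begin{equation}\label{rule}
L_n-L_{n'}\ge c(n-n')\quad\hbox{for the critical orbit of every element of }\cX_n(a).
\end{equation}
Let $\Delta_\infty=\bigcap\Delta_n$. There is no other inductive assumption.

\begin{lemma}\label{good}
Let $a\in\Delta_n$ and $(z,w)\in\cX_n(a)$. For $i\le j\le n$ the critical orbit satisfies
$$L_j\ge cj-K,\qquad L_j-L_i\ge c(j-i)-K\alpha j-\omega(j).$$
\end{lemma}

\begin{proof}
Apply (\ref{rule}) at the times $j,j',j'',\dots$. Stop on reaching a time $\le n_0$, where Lemma \ref{start} applies, or a time $t$ with $t'<i\le t$. In the second case $L_t-L_i\ge(L_t-L_{t'})-K(i-t')\ge-K\alpha j$. This case does not occur if $i=0$.
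\end{proof}

\begin{lemma}\label{crit}
For $a\in\Delta_\infty$ we have $\cC=\bigcap_n\cX_n(a)$ on full tangent orbits with regular past, and {\rm(i)} and {\rm(ii)} of Theorem \ref{t1} hold.
\end{lemma}

\begin{proof}
The definitions give $\cC\subset\cX_n(a)$ for all $n$. Let $(z,w)\in\bigcap\cX_n(a)$ and $\xi_j=DT^{j+1}(z)w$. We have $\|\xi_0\wedge e\|\le Kb$ and $L_j\ge cj-K$. By (\ref{wedge}) and (\ref{coef}), both $\|\xi_j-\sigma_jw_j\|$ and $|\sigma_{j+1}-\sigma_j|$ are at most $(Kb)^{j+1}$. Since $\eta<c$, we have $\sigma_j\to0$. Hence $\|\xi_j\|\le(Kb)^{j+1}\le\delta^{j+1}$. This proves (i) and the first assertion.

Suppose $(z_j,w_j/\|w_j\|)$ is at distance $d$ from $\cC$. By Lemma \ref{good}, for all $i\ge1$,
$$C^{-1}e^{-K\alpha j}\le\|w_{j+i}\|/\|w_j\|\le K^id+\delta^i .$$
The first $i$ for which $\delta^i$ is less than half the left side is at most $K\alpha j+C$. This $i$ gives (ii).
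\end{proof}

\section{Iteration of Curves}

\subsection{Passing through a turn}

\begin{lemma}\label{ret}
Let $p\ge p_0$ and $a\in\Delta_p$. Let $\gamma$ be a graph of length at most $1$ whose unit tangent vectors are returns. Assume that $p\le n_0$ or that $\gamma$ has age $k(p)$.

{\rm(a)} The points with bound period $p$ are covered by at most $e^{\alpha p/2}$ intervals of length at most $e^{-18\eta p}$, on each of which
$$\|(T^j\gamma)'\|\le3e^{\eta p}\ \ (j<p),\qquad\tfrac13e^{\eta p}\le\|(T^p\gamma)'\|\le Ke^{\eta p}.$$

{\rm(b)} The points with bound period greater than $p$ have measure at most $e^{-10\eta p}$.
\end{lemma}

\begin{proof}
Let $k=k(p)$. Cut $\gamma$ into at most $K^k$ cells of length at most $K^{-k}$. Points with bound period at least $p$ lie in $\cX_{p-1}(a)$. So Lemmas \ref{good} and \ref{turn} provide a function $g$ on each cell containing such a point. Up to a negligible error,
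\begin{equation}\label{gw}
(T^{j+1}\gamma)'(x)=g(x)w_j(x),\qquad k\le j<p .
\end{equation}
At these points $|g|\le Ke^{\eta p-L_{p-1}}\le Ke^{(\eta-c)p}$. In a cell, the set $\{|g|\le Ke^{(\eta-c)p}\}$ has at most $K$ components, each of length at most $e^{-18\eta p}$. This proves (b).

If the bound period is exactly $p$, then also $|g|\ge K^{-p}$. For dyadic $\lambda$, take the components $I$ of $\{\lambda\le|g|\le2\lambda\}$ that contain a point $x_1$ of bound period $p$. There are at most $K^kp\le e^{\alpha p/2}$ of them in all. For $x\in I$, the critical orbits of $x$ and $x_1$ differ at time $k$ by at most $K^k\lambda|I|$ in position, by (\ref{gw}). They differ by at most $K^k|I|$ in the vector.

Apply Corollary \ref{shadow} from time $k$ to time $p-1$, with $H=K\alpha p$. Since $\lambda e^{L_{p-1}}\le Ke^{\eta p}$ at $x_1$,
$$d\le e^{K\alpha p}K^ke^{\eta p}|I|\le\tfrac14 .$$
By (\ref{gw}), $\|(T^j\gamma)'\|$ is within a factor $3$ of its value at $x_1$ for $k<j\le p$. For $j\le k$ it is at most $K^k\le e^{\eta p}$.
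\end{proof}

\subsection{Steps}\label{steps}

Choose $q\ge p_0$ with $\delta e^{3cq}\ge K$. Then choose $l_0$ so small that graphs of length at most $l_0$ follow the $f$-orbit of their midpoint closely for $q$ iterates. We require that, as long as $|f'|>4\delta$ along this orbit, the total expansion agrees with that of $f$ up to a factor $2$ and each iterate expands by at least $\delta$. Let $\gamma$ be such a graph, with midpoint $x$.

\begin{itemize}
\item If $|f'(f^ix)|>4\delta$ for all $i<q$, we apply $T^q$ to $\gamma$. This is a step of duration $q$.
\item Otherwise let $i<q$ be the first time with $|f'(f^ix)|\le4\delta$. Then $T^i\gamma$ is a graph of returns. By Lemma \ref{oned} with $n=i+1$ (and by continuity if $f'(f^ix)=0$), $T^i$ expands $\gamma$ by at least $K^{-1}e^{4ci}$. For each $p$ and each interval from Lemma \ref{ret}(a), we apply $T^{i+p}$ to the corresponding part of $\gamma$. This is a step of duration $i+p$.
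\end{itemize}

Every step is regular, so by Lemma \ref{graph} it ends with a graph. At most $e^{\alpha s/2}$ steps from $\gamma$ have duration $s$, and always $s\ge p_0$. The expansion in such a step lies between $E$ and $KE$ for some $E\ge e^{\eta s/2}$.

A step is {\it short} if its image has length at most $l_0$. Otherwise it is {\it long}, and we cut the image into graphs with lengths in $[l_0/2,l_0]$. Choose $p_1$ with $Ke^{-17\eta p_1}\le l_0$. Then steps with $p>p_1$ are short, so long steps last at most $q+p_1$. Choose $r$ so large that drops occur only in steps with $p>p_1$. A step of duration $s$ adds at most $Ks$ to $Q$, because $L$ increases over the step and rises by at most $K$ in each iterate.

\subsection{A large deviation estimate}

In the next statement, $L$ and $Q$ refer to the orbits of the unit tangent vectors of $\gamma$.

\begin{proposition}\label{ld}
Let $\gamma$ be a graph of length $l\le l_0$, let $P\ge p_0$, and let $a\in\Delta_{P+m}$. Assume that $2P\le n_0$ or that $\gamma$ has age $k(2P)$. There is a set $Z\subset\gamma$ with $|Z|\le C\sqrt l\,e^{-\eta P}$, outside of which $L_j\ge-K(P+m)-C$ for $j\le m$. For all $0\le m_0\le m$ and $U>0$,
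$$\big|\{x\in\gamma\setminus Z:\ Q_m-Q_{m_0}\ge U\}\big|\le Ce^{\alpha m-U/K}\big(l+e^{-m_0/K}\sqrt l\,\big).$$
If $a\in\Delta_\infty$, then $Z$ can be taken independent of $m$.
\end{proposition}

\begin{proof}
Apply steps repeatedly, and call the resulting graphs {\it pieces}. From a piece at time $t<m$ we allow the bound periods $p\le P+t$. Points with a longer bound period are put in $Z$. Lemma \ref{ret} applies, because either $p\le2P$, or $p<2t$ and the piece has age $\lfloor t/2\rfloor$. The lower bound on $L_j$ follows, since no completed step contracts.

For a piece $\gamma'$, let $E(\gamma')$ be the product of the numbers $E$ over the steps leading to it. Put
$$\Phi(\gamma')=|\gamma'|/E(\gamma'),\qquad\Psi(\gamma')=\sqrt{l_0|\gamma'|}/E(\gamma')\ \ge\ \Phi(\gamma').$$
The part of $\gamma$ mapped to $\gamma'$ has length at most $\Phi(\gamma')$. One step multiplies the total of $\Phi$ by at most $K$. A short step multiplies $\Psi$ by at most $Ke^{-\eta s/4}$. After a long step, $\Psi\le2\Phi$. Since $p_0$ is large, the children of a piece $\gamma'$ satisfy
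\begin{equation}\label{one}
\sum_{\rm short}e^{\eta s/8}\Psi\le\tfrac14\Psi(\gamma'),\quad
\sum_{\rm long}e^{-\alpha s}\Psi\le\tfrac14\Phi(\gamma'),\quad
\sum_{\rm short}e^{-\alpha s}\Phi\le\tfrac14\Phi(\gamma').
\end{equation}
For a descendant of $\gamma'$, let $S$ and $S'$ be the total durations of the short and of the long steps since $\gamma'$. Summing over all generations,
\begin{equation}\label{all}
\sum_{\rm descendants}e^{\eta S/8-\alpha S'}\Psi\le2\Psi(\gamma').
\end{equation}

By Lemma \ref{ret}(b), a piece $\gamma'$ at time $t$ contributes to $|Z|$ at most
$$\min\big(|\gamma'|,Ke^{-10\eta(P+t)}\big)/E(\gamma')\le Ce^{-5\eta(P+t)}\Psi(\gamma').$$
With (\ref{all}) this gives the bound on $|Z|$.

Now let $x\notin Z$ satisfy $Q_m-Q_{m_0}\ge U$. Follow $x$ to the first piece at a time $\ge m$. Along the way $S'\le m+C$.

Suppose first that some long step ends by time $m_0$. By the last two inequalities in (\ref{one}), the pieces produced by a first long step satisfy $\sum e^{-\alpha t}\Psi\le l$, where $t$ is the time of the piece. From that piece on, $S\ge U/K$. By (\ref{all}), these points have measure at most $Ce^{\alpha m-U/K}l$.

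Otherwise $S\ge\max(m_0-C,\,U/K)$, counted from $\gamma$. By (\ref{all}), these points have measure at most $Ce^{\alpha m-(U+m_0)/K}\sqrt l$.
\end{proof}

\section{Measure of Selected Parameters}

Fix $n>n_0$ and write $k=k(n)$. Since $h$ is chosen last, $k$ is large.

\subsection{Clusters of nearly critical values}

\begin{lemma}\label{cluster}
Let $K^{-n}\le\lambda\le e^{-cn/4}$, and let $J\subset J_h$ be an interval with $|J|\le\lambda$. The triples $(a,z,w)$ with
$$a\in J\cap\Delta_{n-1},\qquad(z,w)\in\cX_n(a),\qquad\|DT_a^{k+1}(z)w\|\le\lambda$$
can be divided into at most $C^k$ classes with the following property. For each triple $(a,z,w)$ there is a vector $\psi$ with $\|\psi-\partial_af_a(x)e\|\le Kb$ such that, for all $(a',z',w')$ in its class,
$$\|z'-z\|\le C^k\lambda^{1/\ell},\qquad\big\|T_{a'}^{k+1}z'-T_{a'}^k\big(T_az+(a'-a)\psi\big)\big\|\le C^k\lambda^{1+1/\ell}.$$
\end{lemma}

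\begin{proof}
We use constants $C_1\ll C_2\ll C_3$. Each triple is the end of a regular segment of length $k$, starting from a unit vector $\chi$ at a point $\zeta\in T_a^kM$. Regularity gives $\|DT_a^j(\zeta)\chi\|\ge C^{-k}$ for $j\le k$. Since $\theta$ is small, $|J|\le(KC_3)^{-k}$. So Lemma \ref{cover} divides the triples into $C^k$ groups, within each of which the points $\zeta$ are $C_3^{-k}$-close. Fix a group and one of its members, whose data we mark with a bar.

\head{A reference curve.} For $a\in J$ and $\|\zeta-\bar\zeta\|\le2C_1^{-k}$, the lengths of the vectors $DT_a^j(\zeta)\bar\chi$, $j\le k$, are within a factor $2$ of their values at $(\bar a,\bar\zeta)$. By Lemma \ref{graph}, $T_a^k$ maps the segment $\{\bar\zeta+t\bar\chi:|t|\le C_1^{-k}\}$ onto a graph $\Gamma_a$. Its base contains $I=\{|x-\bar x|\le C_2^{-k}\}$, and $I$ contains the $x$-coordinate of every member of the group.

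The map $(x,a)\mapsto\Gamma_a(x)$ has $C^2$ norm at most $C^k$. The vector $\partial_a\Gamma_a(x)$ is vertical, and it differs from $\partial_aT_a^k$ by a multiple of $\Gamma_a'$. So (\ref{wedge}) and regularity give
\begin{equation}\label{slow}
\|\partial_a\Gamma_a\|\le\|\partial_aT_a^k\wedge\Gamma_a'\|\le K\sum_{j<k}(Kb/\delta)^j\le K .
\end{equation}

\head{Every member is near the curve.} Let $(a,z,w)$ be in the group. Consider the path $\zeta(s)=\zeta+s(\bar\zeta-\zeta)+t(s)\bar\chi$, where $t(0)=0$ and $t(s)$ keeps the $x$-coordinate of $T_a^k\zeta(s)$ constant. We have $|t'|\le(K/\delta)^kC_3^{-k}$. So the path is defined for $0\le s\le1$, and it ends on the segment.

Let $\xi$ be the velocity of the path. By (\ref{wedge}) and (\ref{coef}), $DT^j\xi=\sigma_jDT^j\bar\chi+O(C^kb^j)$. Apply $dx\circ DT^{k-j}$. The left side vanishes, so $\sigma_j=O(C^kb^j)$. Therefore
$$\|T^j\zeta(0)-T^j\zeta(1)\|\le C^kb^j,\qquad j\le k .$$
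Taking $j=k$ shows that $z-\Gamma_a(x)$ is negligible.

Next take $j=\lfloor k/2\rfloor$. The operators $DT^{k-j}$ at the two points differ negligibly, and they map vectors of norm at most $C^k$ to $w$ and to $\Gamma_a'(x)$. By (\ref{wedge}), $w\wedge\Gamma_a'(x)$ is negligible. Both are horizontal unit vectors, so $w=\pm\Gamma_a'(x)$ up to a negligible error.

\head{The classes.} Apply Lemma \ref{turn} to $\Gamma_{\bar a}$ at $\bar x$. Since $|J|\le\lambda$, we have $(T_a^{k+1}\Gamma_a)'=g\,w_k+O(C^k\lambda)$ on $I$ for all $a\in J$. So every member satisfies $|g(x)|\le C^k\lambda$. Divide the group according to the component of $\{|g|\le C^k\lambda\}$ that contains $x$.

There are at most $K$ components. Each has length at most $C^k\lambda^{1/\ell}$, and on it $\|(T_{a'}^{k+1}\Gamma_{a'})'\|\le C^k\lambda$. So for two members of one class,
$$\|T_{a'}^{k+1}z'-T_{a'}^{k+1}\Gamma_{a'}(x)\|\le C^k\lambda^{1+1/\ell}.$$
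Finally, $T_{a'}\Gamma_{a'}(x)=T_az+(a'-a)\psi+O(C^k\lambda^2)$ with $\psi=\partial_a(T_a\Gamma_a(x))$. The estimate on $\psi$ follows from (\ref{slow}).
\end{proof}

\subsection{The parameters deleted at time $n$}

\begin{proposition}\label{del}
The outer measure of $\Delta_{n-1}\setminus\Delta_n$ is at most $he^{-\alpha n/K}$.
\end{proposition}

Summing over $n>n_0=\lfloor|\log h|/K\rfloor$, we find a compact set $\Delta\subset\Delta_\infty$ with $|J_h\setminus\Delta|\le h^{1+\kappa}$. With Lemma \ref{crit}, this proves Theorem \ref{t1}.

\begin{proof}
For each deleted $a$, choose an element $(z,w)$ of $\cX_n(a)$ that violates (\ref{rule}). Lemma \ref{good} holds for its critical orbit up to time $n-1$. So $L_i-L_j\le K_1\alpha n$ for $i\le j<n$, with a fixed $K_1$. By Lemma \ref{start}, $n_*<n$. Put $m=\lceil K_2\alpha n\rceil$, where $K_2\gg K_1$.

\head{Step 1. A time and a scale.} We attach to $a$ a time $n_1<n$, the integer $R=\lfloor L_{n_1}\rfloor$, and an interval $J\ni a$.

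{\it Case A: $n_*\le n-m$.} Let $n_1$ maximize $L_j+\alpha^2j$ on $[0,n-m]$. By Lemma \ref{good}, $n_1\ge n-K\alpha n$. The number $\rho=e^{-R-11K_1\alpha n}$ is less than $h$. Cut $J_h$ into equal intervals with length in $[\rho/2,\rho]$, and let $J$ be the one containing $a$. Put $H=K_1\alpha n$.

{\it Case B: $n_*>n-m$.} Let $n_1=n_*$, $J=J_h$ and $H=\omega(n)$. Here $|J|e^R$ is within a factor $K$ of $e^{-\alpha^2n_1}$.

In both cases $R\ge cn/2$ and $n-n_1\le K\alpha n$. On the time interval $[0,n_1]$,
\begin{equation}\label{scale}
D_j\le H,\qquad L_j\le L_{n_1}+\alpha^2(n_1-j),\qquad e^{10H}e^R|J|\ll1 .
\end{equation}

\head{Step 2. Classes.} By (\ref{wedge}) and (\ref{coef}), $DT^{k+1}(z)w=\sigma w_k$ up to a negligible error, for some $\sigma$. Hence $DT^{n_1+1}(z)w=\sigma w_{n_1}$ up to a negligible error. The latter vector is shorter than $e^{\eta n}$, so
$$\|DT^{k+1}(z)w\|\le\lambda:=e^{2\eta n-R}.$$
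Since $R/\ell\ge10\eta n$,
\begin{equation}\label{lam}
\lambda^{1/\ell}\le e^{-9\eta n},\qquad\lambda^{1+1/\ell}\le e^{-R-7\eta n}.
\end{equation}
Fix the case, $n_1$, $R$, $J$ and a class from Lemma \ref{cluster}. We will show that the deleted parameters with these data have outer measure at most $C|J|e^{-\alpha n/K}$. This suffices. Indeed there are at most $Kn^2$ choices of the first three data, the intervals $J$ have total length $2h$, and $\theta$ is small enough to absorb the factor $C^k$.

From now on, $(a,z,w)$ is one fixed chosen triple with these data, and $(z_j,w_j)$ is its critical orbit.

\head{Step 3. Space derivatives and $a$-derivatives.} Let $\xi_j$ be the derivative of $T_{a'}^j(z_0+(a'-a)\psi)$ with respect to $a'$ at $a'=a$. Then $\xi_{j+1}=DT(z_j)\xi_j+\partial_aT(z_j)$, so $\|\xi_j\wedge w_j\|\le K\sum_{i\le j}(Kb)^{j-i}e^{L_i}$. By (\ref{coef}) and Lemma \ref{good}, the coefficients $\sigma_j$ of $\xi_j$ satisfy
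$$\|\xi_j-\sigma_jw_j\|\le Ke^{K\alpha j+\omega(j)},\qquad|\sigma_{j+1}-\sigma_j|\le Ke^{-cj/2}.$$
For fixed $j$, as $\delta,b,h\to0$, $\sigma_j$ tends to the $j$th partial sum of a series in (H4). Put $n_2=\lceil\beta n\rceil$ and $\tau=\sigma_{n_2}$. It follows that $K^{-1}\le|\tau|\le K$.

\head{Step 4. A curve in phase space.} For $a'\in J$, let $(\hat z_j,\hat w_j)$ be the tangent orbit of $(z_0+\tau(a'-a)e,\ e)$ under the {\it fixed} map $T_a$. By (\ref{scale}) and Corollary \ref{shadow}, $\|\hat w_j-w_j\|\le\frac14\|w_j\|$ for $j\le n_1$. So these orbits are regular on $[0,n_1]$.

By Lemma \ref{graph}, $a'\mapsto\hat z_{n_1}$ parametrizes, with distortion at most $2$, a graph $\gamma$ of age $\lfloor n_1/2\rfloor$. Its length $l\le l_0$ is within a factor $K$ of $|J|e^R$.

Apply Proposition \ref{ld} to $\gamma$ over $n-n_1$ iterates, with $P=m$, $m_0=\max(0,n'-n_1)$ and $U=c\alpha n/5$. In Case A we have $m_0\ge m-\lceil\alpha n\rceil$, so $e^{-m_0/K}l^{-1/2}\le1$ when $K_2$ is large. In Case B we have $l^{-1/2}\le Ke^{\alpha^2n}$. In both cases $e^{-\eta P}l^{-1/2}\le e^{-\alpha n}$ and $e^{\alpha(n-n_1)}\le e^{K\alpha^2n}$. So the two exceptional sets of the proposition have relative measure at most $Ce^{-\alpha n/K}$ in $\gamma$.

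Suppose that $\hat z_{n_1}$ is not exceptional. Then
\begin{equation}\label{hat}
\|\hat w_j\|\ge e^{-K\alpha n}\|\hat w_{n_1}\|\ \ (n_1\le j\le n),\qquad\log\frac{\|\hat w_n\|}{\|\hat w_{n'}\|}\ge c(n-n')+2 .
\end{equation}
The second inequality follows from Lemma \ref{drops} on $[\max(n',n_1),n]$. If $n'<n_1$, which happens only in Case B, we also use Lemma \ref{start} on $[n',n_1]$.

\head{Step 5. Comparison.} Let $(a',z',w')$ be a chosen triple with the same data, and let $(z_j',w_j')$ be its critical orbit. By the choice of $\beta$ and $\theta$, $K^{n_2}C^k\le e^{\eta n}$. Lemma \ref{cluster}, (\ref{lam}), Step 3 and Taylor's formula give
\begin{align*}
\|z_{n_2}'-\hat z_{n_2}\|&\le|J|\,\|\xi_{n_2}-\tau w_{n_2}\|+e^{\eta n}\big(|J|^2+\lambda^{1+1/\ell}\big)\le e^{-R+K\alpha n},\\
\|w_{n_2}'-\hat w_{n_2}\|&\le e^{\eta n}\lambda^{1/\ell}\le e^{-8\eta n}.
\end{align*}
Apply Corollary \ref{shadow} along $(\hat z_j,\hat w_j)$ from $n_2$ to $n_1$. The growth over this stretch is at most $Ke^{R-c\beta n}$. So the corollary holds with $d\le e^{K\alpha n-c\beta n}$.

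The remaining $n-n_1$ iterates multiply errors by at most $e^{K\alpha n}$. Suppose that (\ref{hat}) held for $a'$. Since $\alpha\ll\beta$, its first part would make $\|w_j'\|$ and $\|\hat w_j\|$ agree within a factor $2$ for $n'\le j\le n$. Its second part would then give (\ref{rule}) for $(z',w')$, contrary to the choice of this return. So $a'$ corresponds to an exceptional point of $\gamma$.
\end{proof}

\bigskip\centerline{\bf PART II \ \ PROPERTIES OF THE SELECTED MAPS}

\medskip\noindent From here on $a\in\Delta_\infty$.

\section{Hyperbolic Behavior}

The steps of Sect.~\ref{steps} can be applied to a single horizontal vector, with no restriction on the bound period. Such a {\it run} stops only at a return with infinite bound period. At the end of each step, the orbit is regular and $L_t\ge\eta t/2$. It is also regular at the time it stops.

\head{Proof of Theorem \ref{t2}(2).} Start a run at a time when $\|w_j\|$ exceeds half its supremum. The whole past of this vector is regular. The orbit is bounded, so the run stops. By Lemma \ref{crit}, it stops at a multiple of a vector of $\cC$. \qed

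\head{Proof of Theorem \ref{t2}(1).} Suppose that $\mu$ is ergodic and its largest exponent is less than $\eta/2$. For large $s$, the function $\varphi=\frac1s\log^+\|DT^s\|$ has $\int\varphi\,d\mu<\eta/2$. By subadditivity and Birkhoff's theorem, a typical $z$ satisfies
\begin{equation}\label{birk}
\log\|DT^n(T^tz)\|\le n\int\varphi\,d\mu+o(n+t).
\end{equation}
So every run along the orbit of $z$ stops.

Start the first run at $(z,e)$. When the $i$th run stops, after $t_i$ iterates, start the next one on the critical orbit of the return at which it stopped. This return lies in $\cX_n(a)$ for $n=\max(n_0,\lfloor t_i/3\theta\rfloor)$. By Lemma \ref{good}, the new vector satisfies $L_n\ge cn-K$. It also satisfies $L_n\le Kt_{i+1}+\eta n$.

Hence $t_{i+1}\ge n/K\ge2t_i$. Therefore $n\to\infty$, and run $i+1$ starts at a time $O(n)$. Now $L_n\ge cn-K$ contradicts (\ref{birk}). \qed

\section{SRB Measures}

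\subsection{Hyperbolic times}

We use Proposition \ref{ld} with $P=\lfloor n_0/2\rfloor$, for which no age is needed. Taking $m_0=0$ and $U=K\alpha m+{\rm const}$ gives bounds that are summable in $m$. Let $G_y$ be the set of points of the line $N\times\{y\}$ at which $\limsup Q_m/m\le K\alpha$. Its complement has measure at most $Ce^{-\eta n_0/2}\le h^\kappa$, after reducing $\kappa$.

\begin{lemma}\label{hyp}
There is $l_1\le l_0$, independent of $h$, with the following property. Every interior point of the line that lies in $G_y$ has a set of times $n$, of lower density at least $\frac12$, at which an interval around the point is mapped by $T^n$ onto a graph of length $l_1$. On this interval the distortion of $T^n$ is at most $3$, and $\|w_j\|\le Ce^{-2c(n-j)}\|w_n\|$ for $j\le n$.
\end{lemma}

\begin{proof}
Take the times $n$ with $Q_n-Q_j\le c(n-j)/100$ for all $j<n$. The other times up to $m$ are covered by disjoint intervals $(j,n]$ on which this inequality fails. So they number at most $100Q_m/c<m/2$, for large $m$.

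At a chosen time, Lemma \ref{drops} gives $D_j\le c(n-j)/20+3r$ and $L_j\le L_n-2c(n-j)+3r$. Hence $\sum_{j<n}e^{D_j+2D_{j+1}+L_j}\le Ce^{L_n}$. Let $|x'-x|\le C^{-1}e^{-L_n}$. By Lemma \ref{lin}(b) and induction on $j$, we get $\|w_j'-w_j\|\le\frac12\|w_j\|$ and $\|z_j'-z_j\|\le2|x'-x|e^{L_j}$. Now apply Lemma \ref{graph}.
\end{proof}

\subsection{Sliding along stable manifolds}

In this subsection, $C$ may depend on $T$.

\begin{lemma}\label{hol}
There is $\rho>0$ with the following property. Let $\gamma\subset TM$ be a graph of length $l_1$. Let $\tilde\gamma$ be the graph of a $1$-Lipschitz function, uniformly $\rho$-close to $\gamma$. There is a set $G\subset\gamma$ with $|G|\ge l_1/2$, depending only on $\gamma$, such that for every null set $X\subset\tilde\gamma$, almost every point of $G$ is forward asymptotic to a point of $\tilde\gamma\setminus X$.
\end{lemma}

\begin{proof}
Let $G$ be the set of points at distance at least $l_1/10$ from the ends of $\gamma$ at which $Q_m\le K\alpha m+C$ for all $m$. By Proposition \ref{ld}, $|G|\ge l_1/2$ for a suitable $C$. At $z\in G$, Lemma \ref{drops} gives $L_j\ge2cj-C$ and $D_j\le K\alpha j+C$ along the whole forward orbit.

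Let $\sigma^i(\xi)$ be the limit of the coefficients in (\ref{split}), and put $\Pi_i\xi=\xi-\sigma^i(\xi)w_i$. Then
$$\|\sigma^i\|\le Ke^{2D_i-L_i},\qquad\|DT^{j-i}(z_i)\Pi_i\|\le Ke^{2D_i}(Kb)^{j-i}.$$
Write $T(z_i+\xi)=z_{i+1}+DT(z_i)\xi+R_i(\xi)$. For small $\chi\in\ker\sigma^0$, consider Perron's equation
$$\xi_j=DT^j\chi+\sum_{i<j}DT^{j-i-1}\Pi_{i+1}R_i(\xi_i)-\sum_{i\ge j}\sigma^{i+1}(R_i(\xi_i))\,w_j .$$
The $R_i$ are quadratically small. So the right side is a contraction on a ball of uniform radius for the norm $\sup_jb^{-j/2}\|\xi_j\|$. We obtain a stable hypersurface of uniform size, of the form $\{z+\chi+\phi(\chi)w_0\}$ with $\phi$ continuous and $\phi(\chi)=O(\|\chi\|^2)$.

The curve $\gamma$ crosses this hypersurface transversally at $z$. By the intermediate value theorem, $\tilde\gamma$ meets it at a point $\tilde z$, and $\|T^j\tilde z-z_j\|\le C\sqrt\rho\,b^{j/2}$.

Let $z'\in G$ be at a small distance $d$ from $z$, and put $\tilde d=\|\tilde z'-\tilde z\|$. We claim that $d\le C\tilde d$. We may assume $\tilde d\le d$. Let $n$ be the largest integer with $d\le e^{-L_n-cn}$, so that $d\ge K^{-n}$. By Corollary \ref{shadow}, $\|T^nz'-T^nz\|\ge\frac12de^{L_n}$.

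By Lemma \ref{lin}(b), the vector $w_0$ grows along the orbit of $\tilde z$ as it does along that of $z$, up to a factor $2$. Corollary \ref{shadow} and Lemma \ref{lin}(a) then give $\|DT^n\|\le Ce^{L_n}$ on the ball of radius $d$ about $\tilde z$. So $\frac12de^{L_n}\le Ce^{L_n}\tilde d+2b^{n/2}$, which proves the claim.

Thus $z\mapsto\tilde z$ locally has a Lipschitz inverse, and the preimage of $X$ is null.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

Let $\mathcal V$ be the set of unstable curves in $\Omega$ that are uniform limits of graphs of length $l_1$ in $TM$, and on which almost all points are generic for one ergodic measure. Two curves of $\mathcal V$ at distance less than $\rho/2$ are $\rho$-close to a common graph. By Lemma \ref{hol}, they carry the same measure. Since $\Omega$ is compact, only finitely many measures arise from $\mathcal V$. It is enough to show that every set $E\subset G_y$ of positive measure contains a point generic for an SRB measure among them.

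Choose $E'\subset E$ of positive measure on which the density of $E$ in small intervals tends to $1$ uniformly. For each $n$, consider the intervals given by Lemma \ref{hyp} for points of $E'$. Select a finite disjoint subfamily $\mathcal I_n$ that has at least one fifth of the measure of their union. To $I\in\mathcal I_n$ attach the graph $T^nI$ together with its past $T^{n-1}I,\dots,I,I,\dots$. Let $\nu_m$ be the measure that gives this object the mass $|I|/m$, for all $n\le m$.

All these curves lie in the compact set $\Omega\cup\bigcup_nT^n(N\times\{y\})$, and they are equicontinuous. So a subsequence of $\nu_m$ converges to a measure $\nu$. By Lemma \ref{hyp}, $\nu\ne0$ and $\nu$ is carried by unstable curves with their pasts.

Along a further subsequence, the averages of the images of length on the line, recorded with their pasts, converge to an invariant measure $\hat\mu$ on the space of backward orbits. By the distortion bound,
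\begin{equation}\label{dom}
\int{\rm Leb}_\gamma\,d\nu(\gamma)\le C\hat\mu .
\end{equation}

For $\hat\mu$-almost every orbit, the forward and backward averages converge to the same ergodic measure. Backward averages are constant along an unstable curve. By (\ref{dom}), $\nu$-almost every curve therefore belongs to $\mathcal V$.

Choose a measure $\mu$ that arises from a set of curves of positive $\nu$-measure. Restrict (\ref{dom}) to the orbits generic for $\mu$ and project to $M$. The right side becomes a multiple of $\mu$. Together with Theorem \ref{t2}, this shows that $\mu$ is an SRB measure.

Take one of these curves, $\tilde\gamma$, in the support of $\nu$. It is a limit of graphs $T^nI$ with $I\in\mathcal I_n$ and $n\to\infty$. For large $n$, the image of $E\cap I$ fills more than half of such a graph. By Lemma \ref{hol}, some point of $E$ is generic for $\mu$. \qed

\appendix
\section{Examples and Counterexamples}

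\subsection{The families of Wang and Young}\label{A1}

These families have the form $(F(x,y,a)+bu,\ bv)$, where $F$ is $C^3$ and $u,v$ are bounded in $C^2$. Substituting $y=\sqrt b\,y'$ gives (\ref{map}), with $f_a=F(\cdot,0,a)$ and a perturbation of $C^2$ norm $O(\sqrt b)$.

By \cite[Lemma 2.5]{WY1}, the derivative of their map $f$ grows exponentially along orbits that stay away from the critical points. It also grows exponentially, with uniform constants, up to the first entry into any small critical neighborhood. This gives (H2) and (H3). By \cite[Lemma 6.1]{WY1}, their transversality condition is (H4).

\subsection{Smooth interval maps, and Corollary \ref{c1}}\label{A2}

Let $f$ be a $C^\infty$ interval map that satisfies (H1) and (H2) and has only repelling cycles. We check (H3) by showing that $|(f^n)'(x)|$ is unbounded. Use a coordinate in which $|f(x)-f(\hat x)|=|x-\hat x|^m$ near each critical point, $m$ being its order. Let $U(t)$ be the critical neighborhood on which this quantity is less than $t$.

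A theorem of Shen \cite[Theorem 1]{Sh}, restated in \cite[Sect.~2.2]{GS}, says the following for small $t$. Derivatives grow exponentially along orbits that avoid $U(t)$. An orbit that starts within $t$ of a critical value has derivative at least $t^{1/m-1}$ at its first entry into $U(t)$, where $m$ is the order of the critical point it approaches.

So we may assume that the orbit of $x$ accumulates on a critical point. Let $n_i$ be the times of its successive closest approaches, and let $t_i\downarrow0$ be the corresponding values of $|f(f^{n_i}x)-f(\hat x)|$. The derivative from time $n_i+1$ to time $n_{i+1}+1$ is at least $(t_{i+1}/t_i)^{1-1/\ell}$. Hence $|(f^{n_i+1})'(x)|\ge{\rm const}\cdot t_i^{1-1/\ell}$. The first paragraph of Sect.~\ref{B3} does not use (H3). It supplies a further factor $\frac12t_i^{-1+1/2\ell}$, and the product tends to infinity.

\head{Proof of Corollary \ref{c1}.} By Vitali's theorem, $S$ is covered up to small measure by finitely many disjoint intervals $J_h$, centered in $S$, with $h^\kappa$ small. Apply Theorems \ref{t1}--\ref{t3} to each of them. \qed

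\medskip
Consider a real analytic family of interval maps whose critical points keep their number and orders. Suppose that at some parameter all cycles are repelling, and that $\sum_n|(f^n)'(f\hat x)|^{-1}<\infty$ and (H4) hold at all critical points. By \cite[Main Theorem]{GS}, this parameter is a density point of Collet--Eckmann parameters with polynomial recurrence. So almost every such parameter satisfies (H2). For $1-ax^d$, summability implies (H4) by \cite{Le}. For $a$ in a compact subset of $(0,2)$ we take $N=[-s,s]$, with $s$ slightly larger than $1$.

\subsection{Proof of Theorem \ref{t4}}

(1) Let $T_a(x)=1-ax^\ell\phi(x/\rho)$. Here $\phi$ is smooth, even and nondecreasing in $|x|$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Then $\|u\|_{\ell-1}=O(\rho)$.

An SRB measure has no atoms, and it dominates a positive density on some interval $I$. So no image of $I$ meets $(-\rho,\rho)$. By recurrence, $T^kI\cap I\ne\emptyset$ for some $k$. Then $\bigcup_nT^{kn}I$ is an interval that $T^k$ maps monotonically into itself. All orbits in it tend to cycles, which contradicts the absence of atoms.

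\medskip
(2) For a set of $a$ near $2$ of positive measure, $f_a$ is Collet--Eckmann and topologically exact on $I_a=[1-a,1]$; see \cite{BC}, \cite{Y}. By Sect.~\ref{A2}, Step I holds at almost all of these parameters. For such a map, the components of the $n$th preimage of a small interval are exponentially short in $n$ \cite[Corollary A]{RL}. So there are $\chi>0$ and a subset $S$ of positive measure, bounded away from $2$, with the following property for all large $n$. For $a\in S$, the map $f_a^{n-1}$ sends every subinterval of $I_a$ of length $e^{-\chi n}$ onto $I_a$.

Thus any two points of $I_a$ can be joined by a {\it leg}: a sequence of $n$ iterates of $f_a$ with one jump, of size at most $e^{-\chi n}$. Fix one leg for each pair of points.

Put $\rho=5^{-10n}$ and $\sigma=e^{-\chi n/2r}$. Fix $k$, independent of $n$, with $\sigma^k\le\rho^2$. Choose a $\rho$-dense subset $\{a_i\}$ of $S$ with at most $1/\rho$ elements. Let $q_i$ be the positive fixed point of $f_{a_i}$. For each $i$ we form a periodic sequence $x^i$ of period $P=(2k+4)n$ as follows. It runs through the legs
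$$0\to s_1\to0\to s_2\to\cdots\to s_k\to0\to-q_i,$$
spends $2n$ iterates at $q_i$, and comes back to $0$ by a leg. The points $s_j$ lie in $\sigma\mathbb Z\cap[0,1]$.

We choose the $s_j$, one index $i$ at a time, so that any two different shifts of the sequences differ somewhere by at least $\sigma/2$. A shift of $x^i$ by at most $2n$ differs from $x^i$ because $-q_i$ is followed by $q_i$. Any other shift compares $s_1$ with an entry that does not depend on $s_1$. So it forbids at most one value of $s_1$, given the other points. Each shift of an earlier sequence forbids at most one $k$-tuple. The forbidden proportion of tuples is at most $P\sigma+P\sigma^k/\rho<1$.

Let $v(x,y)=(\frac{1-\lambda}2x,\lambda y_1,\lambda y_2,\dots)$, where $\lambda^{2k+4}=e^{-\chi/4r}$. The sequence $x^i$ determines a periodic sequence $y^i$ with $y^i_{t+1}=v(x^i_t,y^i_t)$. The points $y^i_t$ are at mutual distances at least $d=\frac14(1-\lambda)\lambda^P\sigma$, and $d^r={\rm const}\cdot e^{-3\chi n/4}$.

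Let $u(y)$ be a sum of bump functions with disjoint supports, equal to $x^i_{t+1}-f_{a_i}(x^i_t)$ on the ball of radius $d/4$ about $y^i_t$. Then $\|u\|_r\le{\rm const}\cdot e^{-\chi n}d^{-r}$, which tends to $0$ as $n\to\infty$.

Let $|a-a_i|\le\rho$. Near the $i$th cycle, the first coordinate evolves by $f_a$ plus constants. A deviation of at most $\sqrt\rho$ at a visit to $0$ becomes at most $3\rho$. It stays below $5^{4n}\rho<\sqrt\rho$ until the next visit, which comes within $4n$ iterates. The derivative between these visits is less than $\frac12$.

So there is a periodic sequence within $\sqrt\rho\ll d$ of $x^i$, and it gives a periodic orbit of $T_a$. The derivative of $T_a^P$ there is triangular, and both diagonal blocks are contractions. \qed

\section{Computational Proofs}

\subsection{Graphs (Lemma \ref{graph})}

Let $\gamma_j=T^j\gamma$. The $y$-component of $\gamma_n'$ has norm at most $b\Lambda\|\gamma_n'\|$, so $\gamma_n'$ is horizontal. Parametrize all the $\gamma_j$ by the $x$-coordinate of $\gamma_n$. Then $K^{j-n}\le\|\gamma_j'\|\le\Lambda^{n-j}$.

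We show by induction on $m\le\ell$ that $\|\gamma_j^{(m)}\|\le C^{n-j+1}$, where $C$ here depends on $\Lambda$. By the inductive hypothesis, $\gamma_{j+1}^{(m)}=DT\gamma_j^{(m)}+R_j$ with $\|R_j\|\le C^{n-j}$. So $W_j=\gamma_j^{(m)}\wedge\gamma_j'$ satisfies
$$\|W_{j+1}\|\le Kb\|W_j\|+C^{n-j}.$$
The curve $\gamma_0$ is a reparametrized graph or segment. In $\gamma_0^{(m)}$, the term containing the $m$th derivative of the reparametrization is parallel to $\gamma_0'$. Hence $\|W_0\|\le C^{n}$.

For small $b$ it follows that $\|W_j\|\le C^{n-j+1}$. Apply (\ref{coef}) with $\pi_n=dx$, so that $\sigma_n=0$, and sum backward from $n$. This completes the induction. Finally, the $y$-component of $\gamma_n$ is $v\circ\gamma_{n-1}$. Its derivatives up to order $\ell$ are at most $Cb\le1$. \qed

\subsection{Turns (Lemma \ref{turn})}

Let $\pi_j$ be unit functionals norming $w_j(x_0)$, with $\pi_0=dx$. On the stated interval $\pi_j(w_j(x))\ge K^{-1}$ for $j\le k$. Put $\xi_j=(T^{j+1}\gamma)'$, $g_j=\pi_j(\xi_j)/\pi_j(w_j)$ and $g=g_k$. Then $g_0=f_a'+O(b)$ in $C^{\ell-1}$, and
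$$g_{j+1}-g_j=\frac{(\xi_j\wedge w_j)(\pi_{j+1}\circ DT,\ \pi_j)}{\pi_{j+1}(w_{j+1})\,\pi_j(w_j)} .$$
The form $\xi_j\wedge w_j$ is obtained from $\xi_0\wedge e$, which is $O(b)$ in $C^{\ell-1}$, by applying $j$ induced operators. By the remark before (\ref{wedge}), its $C^{\ell-1}$ norm is at most $(Kb)^{j+1}$. The same bound follows for $g_{j+1}-g_j$, and for $\|\xi_j-g_jw_j\|$.

So $g$ is $Kb$-close to $f_a'$ in $C^{\ell-1}$. By (H1), $|g^{(m-1)}|\ge K^{-1}$ throughout the interval, for some $2\le m\le\ell$. By Rolle's theorem, $g$ takes each value at most $m-1$ times. If $|g|\le\lambda$ on an interval $I$, a divided difference at $m$ equally spaced points gives $|I|^{m-1}\le K\lambda$. \qed

\subsection{One-dimensional dynamics (Lemma \ref{oned})}\label{B3}

Let $x\ne\hat x$ be near a critical point $\hat x$. Put $t=|f(x)-f(\hat x)|$, so that $|f'(x)|\ge K^{-1}t^{1-1/\ell}$. Let $X_j=|(f^j)'(f\hat x)|$, and let $p$ be the first $j$ with $X_j\ge t^{-1+1/2\ell}$. By (H2), $p$ is comparable to $|\log t|$, and $\sum_{j\le p}tX_j/|f'(f^{j+1}\hat x)|\to0$ as $t\to0$. By induction, $|(f^j)'|$ is within a factor $2$ of $X_j$ between $f\hat x$ and $fx$, for $j\le p$. Hence
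$$|(f^{p+1})'(x)|\ge e^{p/K},\qquad|(f^{j+1})'(x)|\ge K^{-1}e^{j/K}|f'(x)|\quad(j\le p).$$

Call a point {\it ordinary} if its orbit contains no critical point. We claim that every $x_0\in N$ has a neighborhood, with constants $c$ and $K$, in which the following holds. Each ordinary $x$ has a time $n\ge1$ such that $|(f^n)'(x)|\ge e^{4cn}$ and the inequality of the lemma holds at all times up to $n$.

If $x_0$ is ordinary, take the time given by (H3). Otherwise let $f^mx_0$ be the first critical point on its orbit, and take $n=m+p+1$, where $p$ belongs to $f^mx$. This proves the claim.

By compactness the constants can be made uniform. Cutting an orbit into such blocks proves the lemma for ordinary points, and these are dense. \qed

\subsection{Drops (Lemma \ref{drops})}

Consider a stretch of $m$ iterates with no drop. After the first iterate the vector is horizontal, and each further iterate multiplies its length by $|f'(x_j)|+O(b+h)$. So $|f'(x_j)|\ge e^{-r}/2$ at these times.

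Cut the rest of the stretch into blocks of length $\lceil(r+K)/c\rceil$, the last one possibly shorter. For small $b$ and $h$, Lemma \ref{oned} shows that $L$ gains at least $4cs-r-K$ over a block of length $s$. So $L$ gains at least $3cm-3r$ over the stretch.

A drop of size $d>r$ costs at most $d+3c\le2d$ relative to the rate $3c$. It also begins a new stretch, which costs $3r\le3d$. \qed

\subsection{Getting started (Lemma \ref{start})}

It suffices to treat $j\le|\log h|/c$, since the conclusion then forces $\min(n,n_*)$ to lie in this range. Because $\|u\|_\ell\le h^K$, over these times the $x$-components of points and vectors agree with those given by $f_a$, up to an error $h^2$.

Let $\hat x$ be the critical point near $x$. Put $X_j=|(f^j)'(f\hat x)|$ and $s=|f'(x)|\le8\delta$. Letting the point tend to $\hat x$ in Lemma \ref{oned} gives $X_j\ge K^{-1}e^{4cj}$.

The distances $d_j=|f_a^{j+1}x-f^{j+1}\hat x|$ satisfy
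$$d_0\le K(s^{1+1/\ell}+h),\qquad d_{j+1}\le|f'(f^{j+1}\hat x)|d_j+Kd_j^2+Kh .$$
So as long as $\sum_{i<j}(d_i+h)/|f'(f^{i+1}\hat x)|\le K^{-1}$, we have
\begin{equation}\label{copy}
d_j+h\le KX_j(s^{1+1/\ell}+h),\qquad\tfrac12X_j\le|dx(w_j)|\le2X_j .
\end{equation}

Suppose that (\ref{copy}) holds for some $j<\min(n,n_*)$. Since $j<n_*$, we have $hX_j\le\min(2e^{-\alpha^2j},hK^j)$. Since $j<n$, we have $|f_a'(x)|X_j\le Ke^{\eta j}$, and hence $sX_j\le Ke^{\eta j}$. In particular $s\le Ke^{-3cj}$, and so
$$X_js^{1+1/\ell}\le K\delta^{1/2\ell}e^{-\eta j}.$$
Thus $e^{\alpha^2j/2}(d_j+h)$ is uniformly small when $\delta$ and $h$ are small. By (H2) the sum above stays small. So (\ref{copy}) holds up to time $\min(n,n_*)$.

The $y$-component of $w_j$ has norm at most $b\|w_{j-1}\|$. Therefore $\frac12X_j\le\|w_j\|\le2\max_{i\le j}X_i$. By Lemma \ref{oned} and (H2), $\log(X_j/X_i)\ge4c(j-i)-o(j)$. The lemma follows. \qed

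\end{document}
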